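\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\UU}{\mathscr U}
\newcommand{\VV}{\mathscr V}
\newcommand{\PP}{\mathscr T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\tria}{\mathcal T}
\newcommand{\bA}{\mathbf A}
\newcommand{\bF}{\mathbf F}
\newcommand{\bP}{\mathbf P}
\newcommand{\bT}{\mathbf T}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\be}{\mathbf e}
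\newcommand{\br}{\mathbf r}
\newcommand{\bs}{\mathbf s}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\en}[1]{\|#1\|_{\bA}}
\newcommand{\Bt}{{\rm(B$_{\rm t}$)}}
\newcommand{\Bg}{{\rm(B$_{\rm g}$)}}
\newcommand{\Bs}{{\rm(B$_{\rm s}$)}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\err}{err}

\title[Instance optimality of adaptive wavelet methods]{Instance optimality of adaptive wavelet methods for first order system least squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the adaptive wavelet Galerkin method is \emph{instance optimal}, without any coarsening. For general well-posed equations with condition number $\kappa$, this holds for bulk parameters below $2\sqrt\kappa/(1+\kappa)$, and this threshold is sharp. For first order system least squares formulations of semi-linear elliptic PDEs and of the stationary Navier--Stokes equations, it holds, after two small changes to the method, for \emph{every} bulk parameter below one. The same counting argument proves instance optimality of the standard adaptive finite element method with D\"orfler marking for Poisson's equation.
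\end{abstract}

\maketitle

\section{Introduction}

This paper compares the approximations produced by the adaptive wavelet Galerkin method (\textbf{awgm}) with the best ones available. Our starting point is the work of Rekatsinas and Stevenson \cite{RS}. They write a semi-linear second order PDE as a first order system least squares problem, and solve its normal equations $\bF(\bz)=0$, in wavelet coordinates, with the \textbf{awgm}. For a sufficiently small bulk parameter, they obtain the best algebraic rate in linear complexity.

We strengthen this result in two directions. The comparison of rates is replaced by a comparison with the best approximation at each single accuracy, and the restriction on the bulk parameter is removed.

\subsection{Rate optimality and instance optimality}
The \textbf{awgm} generates trees $\Lambda_0\subset\Lambda_1\subset\cdots$ of wavelet indices, and approximations $\bz_i$ supported on $\Lambda_i$, with errors $e_i:=\|\bz-\bz_i\|$. Each tree is enlarged so as to capture a fraction of the norm of the residual. This fraction is the \emph{bulk parameter}. The benchmark is
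\[
\cN(\eps):=\min\{\#\Lambda\colon \Lambda\text{ is a tree},\ \|\bz-\bz|_\Lambda\|\le\eps\}.
\]
The result of \cite[Thms.~3.3, 3.6, 5.14]{RS} is \emph{rate optimality}: if $\cN(\eps)\lesssim\eps^{-1/s}$, then $\#\Lambda_{i+1}\lesssim e_i^{-1/s}$, and the work obeys the same bound. We call the method \emph{instance optimal} if, for constants $c,C>0$,
\begin{equation}\label{io}
\#\Lambda_{i+1}\le C\big(\#\Lambda_0+\cN(c\,e_i)\big)\qquad\text{for all }i.
\end{equation}
This implies the bound on $\#\Lambda_{i+1}$ for all $s$ at once. It also excludes an excess of unknowns in any intermediate range of accuracies, and it needs no assumption on the growth of $\cN$.

\subsection{Main results}
Let $\kappa$ be the condition number of $D\bF(\bz)$, and let
\[
\mu_*:=\frac{2\sqrt\kappa}{1+\kappa}.
\]

\begin{enumerate}
\item The algorithm of \cite{RS}, unchanged, is instance optimal for bulk parameters below $\mu_*$ (Theorem~\ref{main}). From $\mu_*$ onwards it can miss every algebraic rate, already for a one-dimensional diffusion problem with a rough coefficient (Proposition~\ref{sharp}).
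\item If $D\bF(\bz)$ is a norm limit of band matrices, then \eqref{io} holds for every bulk parameter below one (Theorem~\ref{main}). For this, the trees are kept graded, and they are not enlarged while the algebraic error is too large.
\item The normal equations from \cite{RS} have this property (Theorem~\ref{pde} and Sect.~\ref{Snse}). On simplicial partitions, we also remove the assumption in \cite{RS} that the wavelets for the flux lie in $H(\divv)$. The benchmark then becomes the best approximation of the solution of the PDE alone, rather than of the solution and the flux together.
\item The work is bounded by the sum, over dyadic tolerances, of $\cN$ and the cost of approximating the data (Theorem~\ref{work}). When residual entries are known only up to a relative error, such a sum is unavoidable (Proposition~\ref{lower}).
\item The standard adaptive finite element method for Poisson's equation is instance optimal, for every dimension $n\ge2$, polynomial degree and bulk parameter below one (Theorem~\ref{afem}).
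\end{enumerate}
Theorem~\ref{work} also covers the rule of marking the largest residual entries and adding their ancestors. This is essentially the rule used in the experiments of \cite[\S6]{RS}, where it is noted that the theory does not cover it.

\subsection{Earlier work, and the new argument}
The \textbf{awgm} goes back to \cite{CDD}. Rate optimality without coarsening was proved in \cite{GHS} for bulk parameters below $\kappa^{-1/2}$, and was extended to trees and nonlinear least squares problems in \cite{Ste14}. For finite elements it is due to \cite{Ste07,CKNS}. Diening and Kreuzer \cite{DK} showed by an abstract example that the usual axioms of adaptivity do not allow the restriction on the bulk parameter to be dropped. Recently, Diening and Storn \cite{DS} proved \emph{rate} optimality of the finite element method for Poisson's equation for all bulk parameters below one. Rate optimality of maximum marking is shown in \cite{Li}.

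Instance optimality can be enforced by recurrent coarsening with near-best tree algorithms \cite{BD,BDD}; see \cite{FGN} for a recent example. Without coarsening, it was proved by Diening, Kreuzer and Stevenson \cite{DKS} for a modified maximum marking in two dimensions; see also \cite{IP}. We know of no earlier result of this kind for bulk chasing.

The classical proof compares step $j$ with an optimal tree for a tolerance proportional to $e_j$. This gives $\#\Lambda_{i+1}\lesssim\#\Lambda_0+\sum_{j\le i}\cN(ce_j)$, and algebraic growth of $\cN$ is used to sum the series. We use a single optimal tree $\Lambda^*$, for the final tolerance, and compare step $j$ with
\[
\Lambda^*\cap\Lambda_{j+L},
\]
where $L$ is a constant. By linear convergence this set is accurate enough, and every index of $\Lambda^*$ is charged at most $L$ times. Intersections of meshes are also central in \cite{DKS}, where they are used differently.

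For large bulk parameters we need that the residual is concentrated on few indices. This corresponds to the estimator concentration of \cite{DS}, which is derived there from fractional stability of the Ritz projection. We derive it from polynomial approximation of the inverse, an idea from \cite{DMS}; cf.\ \cite{CNV} for the role of sparse inverses in adaptivity. Our closure estimate is a version of that in \cite{BDD}.

\subsection{Layout of the paper}
Sect.~\ref{Sawgm} describes the method and states the abstract theorems, which are proved in Sect.~\ref{Sproof}. Their sharpness is the topic of Sect.~\ref{Ssharp}. Sect.~\ref{Sell} and \ref{Snse} treat elliptic PDEs and the Navier--Stokes equations, using decay estimates from Appendix~\ref{Sdecay}. Finite elements are treated in Sect.~\ref{Safem}.

We write $\|\cdot\|$ for the $\ell_2$-norm. Constants hidden in $\lesssim$ and $\eqsim$ are independent of iteration counters, trees, tilings and tolerances. Numbered references to \cite{RS} follow its arXiv version.

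\section{The adaptive wavelet Galerkin method (\textbf{awgm})}\label{Sawgm}

Let $\bF$ map a neighborhood of $\bz\in\ell_2(\vee)$ into $\ell_2(\vee)$. We assume that
\begin{enumerate}
\item[(I)] $\bF(\bz)=0$, and $\bF$ is Fr\'echet differentiable at $\bz$;
\item[(II)] $\bA:=D\bF(\bz)$ is symmetric, with spectrum in $[a,b]\subset(0,\infty)$.
\end{enumerate}
We set $\kappa:=b/a$ and $\en{\bv}^2:=\langle\bA\bv,\bv\rangle$.

\subsection{Trees and band matrices}
Each $\lambda\in\vee$ has a level $|\lambda|\in\N_0$, and a location $x_\lambda$ in a fixed bounded subset of $\R^n$. For some $\rho\ge1$, we assume:
\begin{enumerate}
\item[(g1)] Any ball of radius $2^{-\ell}$ contains $x_\lambda$ for a uniformly bounded number of $\lambda$ with $|\lambda|=\ell$.
\item[(g2)] Any $\lambda$ with $|\lambda|>0$ has a parent $\lambda'$, with $|\lambda'|=|\lambda|-1$ and $|x_\lambda-x_{\lambda'}|\le\rho2^{-|\lambda|}$.
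\end{enumerate}
We count $\lambda$ among its own ancestors. By (g2),
\begin{equation}\label{anc}
|x_\lambda-x_\nu|\le\rho2^{-|\nu|}\quad\text{for every ancestor $\nu$ of $\lambda$.}
\end{equation}

\begin{definition}
A \emph{tree} is a finite subset of $\vee$ that contains all indices of level $0$, and all ancestors of its members. A tree $\Lambda$ is \emph{graded} if $\lambda\in\Lambda$, $|\nu|=|\lambda|-1$ and $|x_\nu-x_\lambda|\le2\rho2^{-|\nu|}$ together imply $\nu\in\Lambda$.
\end{definition}

Unions and intersections of trees are trees. For $R\in\N$ and $X\subset\vee$, put
\[
B_R(X):=\bigcup_{\lambda\in X}\big\{\nu\colon \big||\nu|-|\lambda|\big|\le R,\ |x_\nu-x_\lambda|\le2^{R-|\lambda|}\big\}.
\]
Then $\#B_R(X)\lesssim\#X$ (dependent on $R$), $B_{R'}(B_R(X))\subset B_{R+R'+1}(X)$, and $\nu\in B_R(\{\lambda\})$ implies $\lambda\in B_{2R}(\{\nu\})$.

\begin{definition}
A bounded matrix $\mathbf M$ is a \emph{band matrix} if, for some $R$, $\supp\mathbf M\bv\subset B_R(\supp\bv)$ for all $\bv$. It is \emph{band-dominated} if it is a limit of band matrices in the operator norm.
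\end{definition}

The same definition applies to matrices between different index sets that satisfy (g1)--(g2). Sums, products and transposes of band-dominated matrices are band-dominated. So are compact matrices, being norm limits of finite ones.

\subsection{The algorithm and its optimality}

\begin{algorithm}[\textbf{awgm}]\label{alg}
Let $0<\mu_0\le\mu_1<1$, $\beta\in(0,1]$ and $\gamma,\delta>0$. Let $\bZ$ be a neighborhood of $\bz$, $\Lambda_0$ a tree, and $\bz_0\in\ell_2(\Lambda_0)\cap\bZ$. For $i=0,1,\dots$, as long as $\bz_i\ne\bz$:
\begin{enumerate}
\item[(R)] Compute $\br_i$ with $\|\br_i-\bF(\bz_i)\|\le\delta\|\bF(\bz_i)\|$.
\item[(B)] If $\|\br_i|_{\Lambda_i}\|\ge\beta\|\br_i\|$, set $M_i:=\emptyset$ and $\Lambda_{i+1}:=\Lambda_i$. Otherwise determine $M_i\subset\vee\setminus\Lambda_i$ with $\|\br_i|_{\Lambda_i\cup M_i}\|\ge\mu_0\|\br_i\|$, and $\Lambda_{i+1}$, by one of the rules below.
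\item[(G)] Compute $\bz_{i+1}\in\ell_2(\Lambda_{i+1})\cap\bZ$ with $\|\bF(\bz_{i+1})|_{\Lambda_{i+1}}\|\le\gamma\|\br_i\|$.
\end{enumerate}
Call $M\subset\vee\setminus\Lambda_i$ a \emph{competitor} if $\|\br_i|_{\Lambda_i\cup M}\|\ge\mu_1\|\br_i\|$. One of the following rules is used throughout.
\begin{enumerate}
\item[\Bt] \emph{Tree marking.} $\Lambda_i\cup M_i$ is a tree, and $\#M_i\lesssim\#M$ for each competitor $M$ for which $\Lambda_i\cup M$ is a tree. Set $\Lambda_{i+1}:=\Lambda_i\cup M_i$.
\item[\Bg] \emph{Tree marking with grading.} $M_i$ is as in \Bt, $\Lambda_0$ is graded, and $\Lambda_{i+1}$ is the smallest graded tree that contains $\Lambda_i\cup M_i$.
\item[\Bs] \emph{Simple marking.} $M_i\subset\supp\br_i$, and $\#M_i\lesssim\#M$ for each competitor $M$. The set $\Lambda_{i+1}$ is the smallest tree that contains $\Lambda_i\cup M_i$.
\end{enumerate}
\end{algorithm}

With $\beta=1$ and \Bt, this contains \cite[Alg.~3.2]{RS}. For $\beta<1$, the test in (B) prevents algebraic errors from triggering refinement. It is never met when residuals and Galerkin solutions are exact.

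\begin{theorem}\label{main}
Assume that either
\begin{enumerate}
\item[(a)] $\mu_1<\mu_*$, or
\item[(b)] $\bA$ is band-dominated, $\beta\le\sqrt{1-\mu_1^2}\big/(2\kappa)$, and the rule is \Bg\ or \Bs.
\end{enumerate}
Let $\gamma$, $\delta$ and $\bZ$ be sufficiently small. Then there are $\alpha<1$ and $c,C>0$ such that, for all $i$ with $e_i>0$,
\begin{equation}\label{marks}
e_i\le\sqrt\kappa\,\alpha^{i-j}e_j\quad(j\le i),\qquad\quad\sum_{j=0}^i\#M_j\le C\,\cN(ce_i).
\end{equation}
With \Bt\ or \Bg, the method is instance optimal in the sense of \eqref{io}.
\end{theorem}

The constants depend only on $\kappa$, the constants in (g1)--(g2) and in the algorithm, and, in case (b), on the bandwidths needed to approximate $\bA/b$. So for affine $\bF$ they are independent of $\bz$, and in that case one may take $\bZ=\ell_2(\vee)$.

To bound the work we need a condition on the evaluation of residuals. It refines \cite[Cond.~3.5]{RS}, and will be verified in Sect.~\ref{Sell}.

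\begin{condition}\label{res}
For a sufficiently small fixed $\varsigma>0$, there are $R_0\in\N$, a non-increasing function $\cD$, and trees $\Xi(\eps)$ that grow as $\eps$ decreases, with $\#\Xi(\eps)\lesssim\cD(\eps)$, such that the following holds. For each tree $\Lambda$, $\bw\in\ell_2(\Lambda)\cap\bZ$ and $\eps>0$, one can compute in $\cO(\#\Lambda+\cD(\eps))$ operations an $\br$ with
\[
\|\bF(\bw)-\br\|\le\varsigma\|\bF(\bw)\|+\eps,\qquad\supp\br\subset B_{R_0}(\Lambda)\cup\Xi(\eps).
\]
\end{condition}

\begin{theorem}\label{work}
In the setting of Theorem~\ref{main}, assume Condition~\ref{res}, and that {\rm(B)} takes $\cO(\#\supp\br_i+\#\Lambda_{i+1})$ operations. Let $\delta$ be sufficiently small relative to $\gamma$, let $e_0$ be sufficiently small, and let a bound $\bar\eps\ge e_0$ be given. Put $W(\eps):=\#\Lambda_0+\cN(\eps)+\cD(\eps)$. Then {\rm(R)} and {\rm(G)} can be implemented such that, for some $c>0$,
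\[
\#\Lambda_{i+1}\lesssim W(ce_i),
\]
also for the rule \Bs, and the number of operations to compute $\bz_{i+1}$ is
\begin{equation}\label{cost}
\lesssim\sum_{\{l\in\N_0\colon 2^lce_i\le\bar\eps\}}W(2^lce_i).
\end{equation}
\end{theorem}

If $\cN(\eps)+\cD(\eps)\lesssim\eps^{-1/s}$, then \eqref{cost} is $\cO(e_i^{-1/s})$, as in \cite{RS}. For \Bs, the assumption on the cost of (B) is met by approximate sorting with bins. For tree marking it corresponds to \cite[Cond.~3.4]{RS}; see \cite[\S3.4]{Ste14}.

\section{Proof of instance optimality}\label{Sproof}

Let $\delta\le\frac13$, and let $\bZ$ be so small that $\|\bF(\bw)-\bA(\bw-\bz)\|\le\delta\|\bA(\bw-\bz)\|$ on $\bZ$. With $\be_i:=\bz_i-\bz$ and $\bs_i:=\bA\be_i$, we then have
\begin{equation}\label{pert}
\|\br_i-\bs_i\|\le3\delta\|\bs_i\|.
\end{equation}
If $\bP$ denotes the restriction to a set $\Lambda\subset\vee$, then
\begin{equation}\label{PA}
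\|\bP\bA\bv\|^2\le b\en{\bv}^2\quad(\bv\in\ell_2(\vee)),\qquad
\|\bP\bA\bv\|^2\ge a\en{\bv}^2\quad(\bv\in\ell_2(\Lambda)).
\end{equation}

\subsection{Contraction and concentration}
The first lemma is standard, cf.\ \cite{CDD,GHS,Ste14}.

\begin{lemma}\label{contr}
For small $\gamma$ and $\delta$, there is an $\alpha<1$ with $\en{\be_{i+1}}\le\alpha\en{\be_i}$.
\end{lemma}

\begin{proof}
Let $\bP$ be the restriction to $\Lambda_{i+1}$, and $\by$ the $\bA$-orthogonal projection of $\bz$ onto $\ell_2(\Lambda_{i+1})$. Thus $\bP\bA\by=\bP\bA\bz$. Put $\bar\mu:=\frac12\min(\mu_0,\beta)$. By (B) and \eqref{pert}, $\|\bP\bs_i\|\ge\bar\mu\|\bs_i\|$ for small $\delta$. By (G), $\|\bP\bs_{i+1}\|\le2\gamma\|\bs_i\|+\delta\|\bs_{i+1}\|$. So \eqref{PA} gives
\[
\en{\bz_i-\by}^2\ge\kappa^{-1}\bar\mu^2\en{\be_i}^2,\qquad
\en{\bz_{i+1}-\by}^2\le8\kappa\gamma^2\en{\be_i}^2+2\kappa\delta^2\en{\be_{i+1}}^2 .
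\]
Now use $\en{\be_{i+1}}^2=\en{\be_i}^2-\en{\bz_i-\by}^2+\en{\bz_{i+1}-\by}^2$.
\end{proof}

The next lemma says where the residual is located. Its first part sharpens the comparison lemma of \cite{GHS} by means of Kantorovich's inequality.

\begin{lemma}\label{conc}
Let $\Lambda,\Delta\subset\vee$ be disjoint, $\bw\in\ell_2(\Lambda)$, $\be:=\bw-\bz$ and $\bs:=\bA\be$. Suppose that $\|\bz|_{\vee\setminus(\Lambda\cup\Delta)}\|\le\tau\|\be\|$.
\begin{enumerate}
\item[(a)] It holds that $\|\bs|_{\Lambda\cup\Delta}\|\ge(\mu_*-\tau)\|\bs\|$.
\item[(b)] If $\bA$ is band-dominated, then for each $\eta>0$ there is an $R$, independent of $\Lambda$, $\Delta$, $\bw$ and $\bz$, such that
\[
\|\bs|_{\vee\setminus B_R(\Delta)}\|\le\kappa\|\bs|_\Lambda\|+(\kappa\tau+\eta)\|\bs\|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\be=\bP\be+\mathbf d+\mathbf t$, where $\bP$ restricts to $\Lambda$ and $\mathbf d:=\be|_\Delta$. Then $\|\mathbf t\|\le\tau\|\be\|$.

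(a) From $(\bA-a)(b-\bA)\ge0$ we get
\[
(a+b)\langle\bs,\be\rangle\ge\|\bs\|^2+ab\|\be\|^2\ge2\sqrt{ab}\,\|\bs\|\|\be\|.
\]
Hence $\mu_*\|\bs\|\|\be\|\le\langle\bs,\be\rangle\le\|\bs|_{\Lambda\cup\Delta}\|\|\be\|+\tau\|\bs\|\|\be\|$.

(b) Let $\bT:=\mathbf I-b^{-1}\bP\bA$. It is self-adjoint in the $\bA$-inner product, and it leaves $\ell_2(\Lambda)$ invariant. By \eqref{PA}, its $\bA$-norm is at most $1$ on $\ell_2(\vee)$, and at most $q:=1-\kappa^{-1}$ on $\ell_2(\Lambda)$. Since $\be-\bT\be=b^{-1}\bP\bs$, for $m\in\N$ we have
\[
\be-\bT^m\mathbf d=b^{-1}\sum_{l=0}^{m-1}\bT^l\bP\bs+\bT^m\bP\be+\bT^m\mathbf t .
\]
The right-hand side has $\bA$-norm at most $\kappa b^{-1/2}\|\bP\bs\|+b^{1/2}(q^m+\tau)\|\be\|$. Therefore
\[
\|\bs-\bA\bT^m\mathbf d\|\le\kappa\|\bP\bs\|+\kappa(q^m+\tau)\|\bs\|.
\]
Fix $m$ with $\kappa q^m\le\eta/2$. Take a band matrix $\tilde\bA$ with $\|\bA-\tilde\bA\|\le\eta'b$, where $\eta'\le1$, and put $\tilde\bT:=\mathbf I-b^{-1}\bP\tilde\bA$. As $\|\bT\|,\|\tilde\bT\|\le3$ and $\|\bT-\tilde\bT\|\le\eta'$, telescoping gives
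\[
\|(\bA\bT^m-\tilde\bA\tilde\bT^m)\mathbf d\|\le(m+1)3^m\eta'b\|\be\|\le(m+1)3^m\eta'\kappa\|\bs\|.
\]
Choose $\eta'$ so that this is at most $\frac\eta2\|\bs\|$. The vector $\tilde\bA\tilde\bT^m\mathbf d$ is supported in $B_R(\Delta)$, where $R$ depends only on $m$ and the bandwidth of $\tilde\bA$.
\end{proof}

\subsection{Completion of index sets}

\begin{lemma}\label{compl}
Let $\Lambda$ be a graded tree, and let $\Lambda\cup\Delta$ be a tree. Then the smallest tree that contains $\Lambda\cup B_R(\Delta)$ is a subset of $\Lambda\cup B_{R'}(\Delta)$, where $R'$ depends only on $R$ and $\rho$.
\end{lemma}

\begin{proof}
Let $\nu\notin\Lambda$ be an ancestor of an element of $B_R(\{\lambda\})$, where $\lambda\in\Delta$. By \eqref{anc}, $|x_\nu-x_\lambda|\le\rho2^{-|\nu|}+2^{R-|\lambda|}$. If $|\nu|\ge|\lambda|-R$, this gives $\nu\in B_{R'}(\{\lambda\})$. Otherwise, let $\lambda'\in\Lambda\cup\Delta$ be the ancestor of $\lambda$ on level $|\nu|+1$. Then
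\[
|x_\nu-x_{\lambda'}|\le\big(\rho+\tfrac12+\tfrac\rho2\big)2^{-|\nu|}\le2\rho2^{-|\nu|}.
\]
Since $\Lambda$ is graded and $\nu\notin\Lambda$, we have $\lambda'\notin\Lambda$. So $\lambda'\in\Delta$, and $\nu\in B_{R'}(\{\lambda'\})$.
\end{proof}

For $X\subset\vee$, let $\hull(X)$ be the set of all $\nu$ for which some $\lambda\in X$ satisfies $|\lambda|\ge|\nu|$ and $|x_\nu-x_\lambda|\le4\rho2^{-|\nu|}$. Let $X$ be finite and contain the indices of level $0$. Summing a geometric series shows that $\hull(X)$ contains the smallest graded tree that contains $X$, and so also the smallest tree.

\begin{lemma}\label{closure}
Let $X=\{\lambda_1,\dots,\lambda_m\}$, where each $\lambda_j$ has level $0$ or belongs to $B_R(\hull\{\lambda_1,\dots,\lambda_{j-1}\})$. Then $\#\hull(X)\lesssim\#X$ {\rm(}dependent on $R${\rm)}.
\end{lemma}

\begin{proof}
We may omit repetitions from the list. Put $K:=2^R(2^R+4\rho)$. Each $\lambda\in X$ of positive level has a \emph{predecessor} $\lambda'$, earlier in the list, with $|\lambda'|\ge|\lambda|-R$ and $|x_\lambda-x_{\lambda'}|\le K2^{-|\lambda|}$.

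Let $\nu\in\hull(X)$ have level $\ell$, and take $\nu_0\in X$ with $|\nu_0|\ge\ell$ and $|x_\nu-x_{\nu_0}|\le4\rho2^{-\ell}$. Follow the predecessors $\nu_1,\nu_2,\dots$ of $\nu_0$, and stop at the first $t\ge0$ for which $|\nu_t|\le\ell+R$ or $\sum_{r\le t}2^{-|\nu_r|}\ge2^{-\ell}$. The indices $\nu_0,\dots,\nu_t$ are distinct, have level at least $\ell$, and are located within distance $(4\rho+K)2^{-\ell}$ of $x_\nu$. For either reason of stopping, $\sum_{r\le t}2^{\ell-|\nu_r|}\ge2^{-R}$. Summing over $\nu$ and using (g1), we find
\[
2^{-R}\#\hull(X)\le\sum_{\lambda\in X}\sum_{\ell\le|\lambda|}2^{\ell-|\lambda|}\,\#\{\nu\colon|\nu|=\ell,\ |x_\nu-x_\lambda|\le(4\rho+K)2^{-\ell}\}\lesssim\#X.\qedhere
\]
\end{proof}

\subsection{The counting argument}

\begin{proof}[Proof of Theorem~\ref{main}]
The first estimate in \eqref{marks} follows from Lemma~\ref{contr}. Let $\tau>0$ be a small constant, fixed below. Put $c:=\tau/(2\sqrt\kappa)$, and take $L\in\N$ with $\sqrt\kappa\,\alpha^L\le\tau/2$. Fix $i$, and a tree $\Lambda^*$ with $\#\Lambda^*=\cN(ce_i)$ and $\|\bz|_{\vee\setminus\Lambda^*}\|\le ce_i$. For $0\le j\le i$, define
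\[
\Delta_j:=\begin{cases}(\Lambda^*\cap\Lambda_{j+L})\setminus\Lambda_j&\text{if }j+L\le i,\\ \Lambda^*\setminus\Lambda_j&\text{otherwise.}\end{cases}
\]
Then $\Lambda_j\cup\Delta_j$ is a tree. We have $ce_i\le\frac\tau2e_j$, and, if $j+L\le i$, also $\|\bz|_{\vee\setminus\Lambda_{j+L}}\|\le e_{j+L}\le\frac\tau2e_j$. Hence
\begin{equation}\label{good}
\|\bz|_{\vee\setminus(\Lambda_j\cup\Delta_j)}\|\le\tau e_j.
\end{equation}
For $\lambda\in\Lambda^*$, let $t$ be the first index $t\le i$ with $\lambda\in\Lambda_t$, and $t:=i+1$ if there is none. Then $\lambda\in\Delta_j$ implies $t-L\le j<t$. Consequently
\begin{equation}\label{count}
\sum_{j=0}^i\#\Delta_j\le L\,\#\Lambda^*.
\end{equation}

We claim that $\#M_j\lesssim\#\Delta_j$. We may assume that $\|\br_j|_{\Lambda_j}\|<\beta\|\br_j\|$, as otherwise $M_j=\emptyset$.

In case (a), take $\tau:=(\mu_*-\mu_1)/2$. By \eqref{good}, Lemma~\ref{conc}(a) and \eqref{pert}, the set $\Delta_j$ is a competitor when $\delta$ is small. This proves the claim for all three rules.

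In case (b), put $\sigma:=\sqrt{1-\mu_1^2}$, and take $\kappa\tau=\eta=\sigma/8$. Since $\kappa\beta\le\sigma/2$, Lemma~\ref{conc}(b) and \eqref{pert} give
\[
\|\br_j|_{\vee\setminus B_R(\Delta_j)}\|\le\big(\tfrac34\sigma+\cO(\kappa\delta)\big)\|\br_j\|\le\sigma\|\br_j\|
\]
for small $\delta$. So $B_R(\Delta_j)\setminus\Lambda_j$ is a competitor, which proves the claim for \Bs. For \Bg, Lemma~\ref{compl} enlarges it to a competitor $M$ for which $\Lambda_j\cup M$ is a tree and $\#M\lesssim\#\Delta_j$.

The claim and \eqref{count} give the second estimate in \eqref{marks}. For \Bt\ this is \eqref{io}. For \Bg, list $\Lambda_0,M_0,\dots,M_i$ in this order, each by increasing level. We have $\Lambda_j\subset\hull(\Lambda_0\cup M_0\cup\dots\cup M_{j-1})$, and the parent of any $\lambda\in M_j$ lies in $\Lambda_j\cup M_j$. So Lemma~\ref{closure} applies, and yields $\#\Lambda_{i+1}\lesssim\#\Lambda_0+\sum_{j\le i}\#M_j$.
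\end{proof}

\begin{remark}
For \Bs, the proof of \eqref{marks} does not use the tree structure. Without completion to a tree, \eqref{io} therefore holds with $\cN$ defined by unconstrained best $N$-term approximation. This is the setting of \cite{GHS}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{work}]
Take $\varsigma=\delta/3$ and $\eps_{-1}:=\bar\eps$. In step (R) of iteration $j$, apply Condition~\ref{res} with $\eps=\eps_{j-1},\eps_{j-1}/2,\dots$ until $\eps\le\varsigma\|\br\|$. Call the final values $\eps_j$ and $\br_j$. Then
\[
\|\bF(\bz_j)-\br_j\|\le\tfrac{2\varsigma}{1-\varsigma}\|\bF(\bz_j)\|\le\delta\|\bF(\bz_j)\|.
\]
The loop stops at the latest when $\eps\le\frac{\varsigma(1-\varsigma)}{1+\varsigma}\|\bF(\bz_j)\|$. With \eqref{marks}, we infer that $\eps_j\eqsim e_j$.

In step (G), iterate $\bw\leftarrow\bw-b^{-1}\br|_{\Lambda_{j+1}}$, starting from $\bz_j$, where $\br$ approximates $\bF(\bw)$ with tolerance $\eps_j$. Let $\by$ be the $\bA$-orthogonal projection of $\bz$ onto $\ell_2(\Lambda_{j+1})$. Since $\|\br-\bA(\bw-\bz)\|\lesssim\delta(\|\bw-\bz\|+e_j)$, one iteration replaces $\en{\bw-\by}$ by at most $(1-\kappa^{-1}+C\delta)\en{\bw-\by}+C\delta e_j$. For small $\delta$ and $e_0$ the iterates thus stay in $\bZ$, and after $m$ iterations
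\[
\|\bF(\bw)|_{\Lambda_{j+1}}\|\lesssim\big((1-\tfrac1{2\kappa})^m+\delta\big)\|\br_j\|,
\]
with a constant independent of $m$ and $\delta$. So a fixed number of iterations suffices.

For \Bs, we have $M_j\subset B_{R_0}(\Lambda_j)\cup\Xi(\eps_i)$ for $j\le i$. Lemma~\ref{closure}, applied to the list $\Lambda_0,\Xi(\eps_i),M_0,\dots,M_i$, and \eqref{marks} give $\#\Lambda_{i+1}\lesssim W(ce_i)$. For the other rules this bound is contained in Theorem~\ref{main}.

Every residual evaluation has a tolerance $\eps\in\{2^{-l}\bar\eps\colon l\in\N_0\}$ with $\eps\gtrsim e_i$. It acts either on $\Lambda_j$ with $\eps\le\eps_{j-1}$, or on $\Lambda_{j+1}$ with $\eps=\eps_j$. In both cases it costs $\cO(W(c'\eps))$ operations, for some $c'>0$. Step (B) costs $\cO(W(c'\eps_j))$ operations. Since $\eps_j\eqsim e_j$ decays geometrically, each tolerance is used a bounded number of times. This gives \eqref{cost}.
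\end{proof}

\section{Sharpness}\label{Ssharp}

Without an assumption on $\bA$, the range in Theorem~\ref{main}(a) cannot be extended, even if one asks for rate optimality only.

\begin{proposition}\label{sharp}
For each $\kappa>1$ there is a problem $-(Au')'=f$ on $(0,1)$, with $A(x)\in\{1,\kappa\}$, for which $\bA$ has condition number $\kappa$ and $\cN(\eps)\lesssim\log(2/\eps)$ for $\eps\le1$, with the following property. For any $\mu_0\in[\mu_*,1)$, Algorithm~\ref{alg} with exact residuals and Galerkin solutions satisfies $e_i\to0$ and
\[
\#\Lambda_{i+1}\ge e_i^{-\log_2(1/e_i)}.
\]
\end{proposition}

\begin{proof}
On $\{v\in H^1(0,1)\colon v(0)=0\}$, take the basis whose derivatives form the orthonormal Haar system, with its usual tree structure. We identify indices with Haar functions, so that $\bA$ is multiplication by $A$. For $j\ge1$, let $h_j$ be the Haar function with support $I_j:=[2^{-j},2^{1-j}]$, and let $L_j:=2^{j^2}$. On $I_j$, let $A$ have period $2^{-L_j}$. It equals $\kappa$ on a fraction $1/(1+\kappa)$ of each period, and $1$ on the rest. Define $u$, and thereby $f$, by $u'=\sum_j2^{-j}h_j$. The bound on $\cN$ is clear.

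Over each period, $A$ has mean $\bar A=2\kappa/(1+\kappa)$, and $A^2$ has mean $\kappa$. Thus $Ah_j=\bar Ah_j+g_j$, where $g_j$ is a combination of descendants of $h_j$ of level greater than $L_j$. Moreover $\bar A=\mu_*\|Ah_j\|_{L_2}$.

If a tree $\Lambda$ does not contain $h_j$, then all its members are constant on $I_j$, and so orthogonal to $Ah_j$. Therefore the Galerkin solution on $\Lambda_i$ is $\bz|_{\Lambda_i}$, and the residual is $-\sum_{h_j\notin\Lambda_i}2^{-j}Ah_j$. Its infinitely many entries at the $h_j$ together carry exactly the fraction $\mu_*$ of its norm. So the finite tree $\Lambda_{i+1}$ contains an index of level greater than $L_j$, for some $j$ with $h_j\notin\Lambda_i$. For this $j$ we have $\#\Lambda_{i+1}\ge2^{j^2}$ and $2^{-j}\le e_i<1$. Finally, $e_i\to0$ by Lemma~\ref{contr}.
\end{proof}

\begin{remark}
In Theorem~\ref{main}(b), \Bg\ cannot be replaced by \Bt. In the tree of dyadic subintervals of $[0,1]$, let $l_j$ and $r_j$ be the intervals of length $2^{-j}$ immediately to the left and right of $\frac12$. Let $\bA$ be the identity plus entries $\frac12$ at the positions $(l_j,r_j)$ and $(r_j,l_j)$, and let $\bz$ have entries $2^{-j}$ at $l_j$ and zeros elsewhere. Take $\mu_0=\frac12$, $\mu_1>2/\sqrt5$, and exact solves. If $\Lambda_i$ contains $l_1,\dots,l_i$, but neither $l_{i+1}$ nor any $r_j$, then every competing tree contains an $r_j$ with $j>i$, and so has more than $i$ new indices. Hence \Bt\ permits adding $l_{i+1}$ together with $i$ useless indices. Then $\#\Lambda_i\eqsim i^2$, whereas $\cN(ce_i)\eqsim i$.
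\end{remark}

One may ask whether the sum \eqref{cost} can be replaced by its first term. Our analysis uses residuals only up to a relative error. With such information the answer is negative, even for $\bA=\mathbf I$. For $0\le\mathbf t\in\ell_2(\vee)$, let $\cN^\circ_{\mathbf t}(\eps)$ be the least cardinality of a set outside which $\mathbf t$ has norm at most $\eps$.

\begin{proposition}\label{lower}
Let $\bF(\bw)=\bw-\bz$ and $0<\varsigma\le\frac12$. Consider a deterministic method that obtains its information on $\bz$ by requesting single entries $\bF(\bw)_\lambda$, which are returned with relative error at most $\varsigma$. Suppose that it approximates within $\eps$ every $\bz$ with $|z_\lambda|\le t_\lambda$ $(\lambda\in\vee)$. Then in the worst case it makes at least $\sum_{l\ge0}\cN^\circ_{\mathbf t}((2/\varsigma)^l\eps)$ requests.
\end{proposition}

\begin{proof}
Put $K:=2/\varsigma$. For each $\lambda$ we maintain an interval of candidates for $z_\lambda$, initially $[-t_\lambda,t_\lambda]$. Suppose that $\bF(\bw)_\lambda$ is requested while this interval has half-length $h$. Retain the subinterval of half-length $h/K$ at the end farthest from $w_\lambda$, and return $w_\lambda$ minus its midpoint. All retained candidates have distance at least $h/2$ from $w_\lambda$, so the answer is valid for each of them.

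If $\lambda$ is requested $q_\lambda$ times in total, then some consistent $\bz$ has squared distance at least $\sum_\lambda t_\lambda^2K^{-2q_\lambda}$ from the output. Hence $\sum_{q_\lambda\le l}t_\lambda^2\le K^{2l}\eps^2$, and so $\#\{\lambda\colon q_\lambda>l\}\ge\cN^\circ_{\mathbf t}(K^l\eps)$. Sum over $l$.
\end{proof}

If $t_\lambda$ does not increase from parent to child, then each such $\bz$ has $\cN\le\cN^\circ_{\mathbf t}+\#\{\lambda\colon|\lambda|=0\}$. So in this model, the contribution of $\cN$ to \eqref{cost} is optimal, up to the constants and the coarsest level.

\section{Semi-linear 2nd order elliptic PDE}\label{Sell}

\subsection{The least squares formulation}\label{Sls}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz polytope. For $\ell\in\N_0$, let $\cO_\ell$ be conforming partitions of $\bar\Omega$ into closed, uniformly shape regular simplices of diameter $\eqsim2^{-\ell}$. Each $\omega\in\cO_\ell$ has level $|\omega|:=\ell$, and is the union of at least two simplices from $\cO_{\ell+1}$. Let $\partial\Omega$ be split into unions $\Gamma_D$ and $\Gamma_N$ of facets of $\cO_0$. We consider
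\[
-\divv A\nabla u+N(u)=f\ \text{ on }\Omega,\qquad u=g\ \text{ on }\Gamma_D,
\]
where the Neumann datum is included in the functional $f$.

Let $\UU:=H^1(\Omega)$, $\VV_1:=\{v\in\UU\colon v|_{\Gamma_D}=0\}$, $\VV_2:=H^{1/2}(\Gamma_D)'$ and $\PP:=L_2(\Omega)^n$, and let $f\in\VV_1'$ and $g\in H^{1/2}(\Gamma_D)$. If $\Gamma_D=\emptyset$, then $\VV_2$ is omitted, and $\UU$ may be replaced by its mean-zero subspace. If $g=0$, one may take $\UU=\VV_1$ and omit $\VV_2$.

Our assumptions on the PDE are those of \cite[\S5]{RS}. The matrix $A$ is symmetric, uniformly positive definite, and piecewise polynomial w.r.t.\ $\cO_0$. The term $N(u)$ is a polynomial in $(u,\nabla u)$ whose coefficients are piecewise polynomials w.r.t.\ $\cO_0$. There is a solution $u$, near which $N\colon\UU\to\VV_1'$ is twice continuously differentiable. The linearization at $u$ of the variational operator $\UU\to\VV_1'\times\VV_2'$ is a homeomorphism with its range.

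For $\tilde z=(\tilde u,\tilde\theta)\in\UU\times\PP$, put
\[
H_1(\tilde z)(v):=\int_\Omega\tilde\theta\cdot\nabla v+N(\tilde u)v\,dx-f(v),\qquad H_2(\tilde z):=\tilde u|_{\Gamma_D}-g.
\]
Given Riesz bases $\Psi^{\VV_q}$ for $\VV_q$, the least squares functional is
\[
Q(\tilde z):=\tfrac12\Big(\sum_{q=1}^2\|H_q(\tilde z)(\Psi^{\VV_q})\|^2+\|\tilde\theta-A\nabla\tilde u\|_\PP^2\Big).
\]
With $y_q:=H_q(\tilde z)(\Psi^{\VV_q})^\top\Psi^{\VV_q}\in\VV_q$, its derivative is
\begin{equation}\label{DQ}
\begin{split}
DQ(\tilde z)(w,\eta)={}&\int_\Omega\eta\cdot\nabla y_1+y_1DN(\tilde u)w\,dx+\int_{\Gamma_D}y_2w\,ds\\
&+\int_\Omega(\tilde\theta-A\nabla\tilde u)\cdot(\eta-A\nabla w)\,dx .
\end{split}
\end{equation}
Let $\Psi$ be the union of Riesz bases for $\UU$ and for the $n$ factors of $\PP$, and let $\bF(\bw):=DQ(\bw^\top\Psi)(\Psi)$. By \cite[\S2]{RS}, (I)--(II) hold at the coordinate vector $\bz$ of $z:=(u,A\nabla u)$. For $\tilde z=\bw^\top\Psi$ near $z$, we thus have
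\begin{equation}\label{equiv}
\|H_q(\tilde z)\|_{\VV_q'}\lesssim\|\tilde z-z\|_{\UU\times\PP}\eqsim\|\bF(\bw)\|.
\end{equation}

\subsection{Wavelet assumptions and definitions}\label{Swav}
An \emph{$H^1$-space} will mean a space $\{v\in H^1(\Omega)\colon v|_\Gamma=0\}$, where $\Gamma$ is a possibly empty union of boundary facets of $\cO_0$, or the mean-zero subspace of $H^1(\Omega)$. An \emph{$L_2$-space} is $L_2(\Omega)$ or its mean-zero subspace. All polynomial degrees below are bounded by a fixed number.

For each basis, we assume (g1)--(g2) with $x_\lambda\in\bar\Omega$. Let $S_\lambda$ be the closed ball with center $x_\lambda$ and radius $\rho2^{-|\lambda|}$. By (g2), it is contained in the ball of the parent of $\lambda$. We further assume:
\begin{enumerate}
\item[(w1)] $\supp\psi_\lambda\subset S_\lambda$, and $\psi_\lambda$ is a piecewise polynomial w.r.t.\ $\cO_{|\lambda|}$ (for $\VV_2$, w.r.t.\ its facets in $\Gamma_D$).
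\item[(w2)] For $L_2$-spaces, $\int_\Omega\psi_\lambda\,dx=0$ unless $S_\lambda$ meets $\partial\Omega$.
\item[(w3)] For $\VV_2$, $\|\psi_\lambda\|_{L_2(\Gamma_D)}\lesssim2^{|\lambda|/2}$. If $|\lambda|>0$, then $|\int_{\Gamma_D}\psi_\lambda p\,ds|\lesssim2^{-|\lambda|/2}|p|_{H^1(S_\lambda\cap\Gamma_D)}$ for all continuous piecewise polynomials $p$.
\end{enumerate}
Assumption (w3) expresses one vanishing moment, in the local form used in \cite[Prop.~A.5]{RS}. We need no vanishing moments for $H^1$-spaces, and no continuity for $L_2$-spaces. On the other hand, \cite{RS} allows general polytopes in place of simplices.

A \emph{tiling} $\tria$ is a finite partition of $\bar\Omega$ into simplices from $\bigcup_\ell\cO_\ell$, with hanging nodes allowed. The smallest common refinement of two tilings is denoted by $\oplus$. As in \cite[\S5.2]{RS}, we pass between trees and tilings.

For a tree $\Lambda$, let $\tria(\Lambda)$ be obtained from $\cO_0$ by subdividing precisely those $\omega$ that meet $S_\lambda$ for some $\lambda\in\Lambda$ with $|\lambda|=|\omega|+1$. Then $\#\tria(\Lambda)\lesssim\#\Lambda$, and the $\psi_\lambda$ with $\lambda\in\Lambda$ are piecewise polynomials w.r.t.\ $\tria(\Lambda)$. For a tiling $\tria$, $k\in\N_0$, and the index set $\vee_*$ of any of our bases, put
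\[
\Lambda^*(\tria,k):=\{\lambda\in\vee_*\colon S_\lambda\text{ meets some }\omega\in\tria\text{ with }|\omega|\ge|\lambda|-k\}.
\]
This is a tree. Its cardinality is $\lesssim\#\tria$ (dependent on $k$), because the tiles have $\lesssim\#\tria$ ancestors in total. Directly from the definitions,
\begin{equation}\label{distr}
\tria(\Lambda\cup\Lambda')=\tria(\Lambda)\oplus\tria(\Lambda'),\qquad\Lambda^*(\tria\oplus\tria',k)=\Lambda^*(\tria,k)\cup\Lambda^*(\tria',k).
\end{equation}
Furthermore, for some $R=R(k)$,
\begin{equation}\label{near}
\Lambda^*(\tria(\Lambda),k)\subset B_R(\Lambda).
\end{equation}
Indeed, let $S_\nu$ meet $\omega\in\tria(\Lambda)$, where $|\omega|\ge|\nu|-k$. Some $\lambda\in\Lambda$ of level $|\omega|$ is located within distance $\lesssim2^{-|\omega|}$ of $\omega$. For its ancestor $\lambda'$ on level $\min(|\omega|,|\nu|)$, we have $\nu\in B_R(\{\lambda'\})$.

\begin{definition}
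A functional is \emph{piecewise polynomial} w.r.t.\ $\tria$ if, on an $L_2$-space, an $H^1$-space or $\VV_2$, respectively, it has the form
\[
v\mapsto\int_\Omega pv\,dx,\qquad v\mapsto\int_\Omega pv+\vec p\cdot\nabla v\,dx+\int_{\partial\Omega}p_1v\,ds,\qquad v\mapsto\int_{\Gamma_D}p_2v\,ds.
\]
Here $p$ and $\vec p$ are polynomials on each tile, $p_1$ and $p_2$ are polynomials on each boundary facet of a tile, and $p_2\in H^{1/2}(\Gamma_D)$ is continuous.
\end{definition}

\begin{condition}\label{data}
There is a non-increasing function $\cD$ such that, for each $\eps>0$, one can find in $\cO(\cD(\eps))$ operations a tiling $\tria(\eps)$ with $\#\tria(\eps)\le\cD(\eps)$, and piecewise polynomial functionals $f_\eps$, $g_\eps$ w.r.t.\ it, with $\|f-f_\eps\|_{\VV_1'}+\|g-g_\eps\|_{\VV_2'}\le\eps$. The tilings are nested, becoming finer as $\eps$ decreases.
\end{condition}

For piecewise polynomial data, $\cD$ is constant. In general, such tilings \emph{exist} with $\#\tria(\eps)\lesssim\cN(c\eps)$ for small $\eps$. To see this, take optimal trees for the tolerances $2^{-l'}$, and intersect them over all $l'\ge l$. The resulting trees are nested, have at most $\cN(2^{-l})$ elements, and leave an error of at most $2^{1-l}$. If $(\tilde u,\tilde\theta)$ is the corresponding truncation of $z$, then by \eqref{equiv} one can take $f_\eps(v)=\int_\Omega\tilde\theta\cdot\nabla v+N(\tilde u)v\,dx$ and $g_\eps=\tilde u|_{\Gamma_D}$. As in \cite{RS}, \emph{finding} such tilings for general data is an assumption.

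\subsection{The approximate residual evaluation}
We use the two-stage scheme of \cite[\S5.3]{RS}, but we do not integrate by parts. Let $\Lambda$ be a tree, $\bw\in\ell_2(\Lambda)$, $\tilde z=\bw^\top\Psi$, $\eps>0$ and $k\in\N$.
\begin{enumerate}
\item[(s1)] Put $\tria_1:=\tria(\Lambda)\oplus\tria(\eps)$. Let $H_q^\eps$ be $H_q$ with $f_\eps,g_\eps$ in place of $f,g$. For $q=1,2$, compute
\[
\tilde y_q:=\sum_{\lambda\in\Lambda^{\VV_q}(\tria_1,k)}H^\eps_q(\tilde z)(\psi_\lambda)\,\psi_\lambda .
\]
\item[(s2)] Put $\tria_2:=\tria_1\oplus\tria(\Lambda^{\VV_1}(\tria_1,k))\oplus\tria(\Lambda^{\VV_2}(\tria_1,k))$. Let $\phi$ be the functional \eqref{DQ} with $\tilde y_q$ in place of $y_q$. Compute the restriction $\br$ of $\phi(\Psi)$ to $\Lambda^{\UU\times\PP}(\tria_2,k)$.
\end{enumerate}

Let $\cN_u$ be defined as $\cN$, but for the coordinates of $u$ w.r.t.\ $\Psi^\UU$ alone. The discontinuous Alpert multiwavelets \cite{Alp} of degree $m$ consist of an orthonormal basis for the piecewise polynomials of degree $m$ on $\cO_0$ and, for each simplex $\omega$, an orthonormal basis for the piecewise polynomials on its children that are orthogonal to the polynomials on $\omega$. They satisfy our assumptions.

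\begin{theorem}\label{pde}
Under the assumptions of Sect.~\ref{Sls} and \ref{Swav}, the following holds.
\begin{enumerate}
\item[(i)] The matrix $\bA$ is band-dominated. So with \Bg, the \textbf{awgm} is instance optimal for all $0<\mu_0\le\mu_1<1$, provided that $\beta,\gamma,\delta,\bZ$ are as in Theorem~\ref{main}{\rm(b)}.
\item[(ii)] Assume Condition~\ref{data}. For $\tilde z$ near $z$, steps {\rm(s1)--(s2)} take $\cO(\#\Lambda+\cD(\eps))$ operations {\rm(}dependent on $k${\rm)}, and, uniformly in $k$,
\[
\|\bF(\bw)-\br\|\lesssim2^{-k/2}\|\bF(\bw)\|+\eps .
\]
For large $k$, Condition~\ref{res} holds with $\cD(c\,\cdot)$ in place of $\cD$, for some $c>0$.
\item[(iii)] Let the factors of $\PP$ be equipped with Alpert multiwavelets whose degree is at least that of the functions $A\nabla\psi^\UU_\lambda$. Then $\cN(C\eps)\lesssim\cN_u(\eps)$ for some $C>0$. So in Theorems~\ref{main} and \ref{work}, $\cN$ may be replaced by $\cN_u$.
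\end{enumerate}
\end{theorem}

\begin{proof}
(i) Since all terms of $Q$ vanish at $z$, we have $\bA=\mathbf B_1^\top\mathbf B_1+\mathbf B_2^\top\mathbf B_2+\mathbf M$. Here $\mathbf M$ is the Gram matrix of $(-A\nabla\Psi^\UU,\Psi^\PP)$ in $\PP$, and
\[
\mathbf B_1=\big[\langle\Psi^{\VV_1},DN(u)\Psi^\UU\rangle\ \ \langle\nabla\Psi^{\VV_1},\Psi^\PP\rangle\big],\qquad\mathbf B_2=\big[\langle\Psi^{\VV_2},\Psi^\UU\rangle_{L_2(\Gamma_D)}\ \ 0\big].
\]
By Proposition~\ref{band}, all blocks other than the one with $DN(u)$ are band-dominated. If $\tilde u$ is a finite combination of wavelets, then $DN(\tilde u)$ is a first order operator with bounded coefficients. It maps $\UU$ boundedly into $L_2(\Omega)$, and so compactly into $\VV_1'$. By continuity of $DN$, also $DN(u)$ is compact, and so its matrix is band-dominated.

(ii) The functionals $H_q^\eps(\tilde z)$ are piecewise polynomial w.r.t.\ $\tria_1$. So Proposition~\ref{tail} and \eqref{equiv} give
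\[
\|y_q-\tilde y_q\|_{\VV_q}\lesssim\eps+2^{-k/2}\|H_q^\eps(\tilde z)\|_{\VV_q'}\lesssim\eps+2^{-k/2}\|\bF(\bw)\|.
\]
By \eqref{DQ}, the same bound holds for $\|\bF(\bw)-\phi(\Psi)\|$. On each factor of $\UU\times\PP$, the functional $\phi$ is piecewise polynomial w.r.t.\ $\tria_2$. So Proposition~\ref{tail} gives $\|\phi(\Psi)-\br\|\lesssim2^{-k/2}\|\phi(\Psi)\|$, and the error bound follows.

All trees and tilings involved have cardinality $\lesssim\#\Lambda+\cD(\eps)$. The map from coefficients on a tree to tilewise polynomials, and its transpose, can be applied in linear complexity \cite[\S4.3]{Ste14}, \cite[Prop.~5.6]{RS}. What remains are products and integrals of polynomials on tiles and their boundary facets. This proves the bound on the cost.

Let $\Xi(\eps)$ be the index set in (s2) that results when $\tria_1$ is replaced by $\tria(\eps)$. These sets are nested trees of cardinality $\lesssim\cD(\eps)$. By \eqref{distr}, and \eqref{near} applied twice, $\supp\br\subset B_{R_0}(\Lambda)\cup\Xi(\eps)$ for some $R_0=R_0(k)$.

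(iii) Let $\Lambda$ be a tree that realizes $\cN_u(\eps)$, and $\tilde u$ the corresponding truncation of $u$. Then $A\nabla\tilde u$ is a piecewise polynomial w.r.t.\ $\tria(\Lambda)$. It thus lies in the span of the multiwavelets with indices in $\Lambda^\PP(\tria(\Lambda),0)$, a tree of cardinality $\lesssim\#\Lambda$. Finally, $\|z-(\tilde u,A\nabla\tilde u)\|_{\UU\times\PP}\lesssim\eps$.
\end{proof}

For linear problems, the constants in (i) are independent of $f$ and $g$. For nonlinear ones they depend on $u$, but only through $DN(u)$.

\section{Stationary Navier--Stokes equations}\label{Snse}

Let $n\in\{2,3,4\}$. In the velocity--pressure--velocity gradient formulation of \cite[\S7.1]{RS}, the unknown is $(\vec u,p,\underline\theta)\in H^1_0(\Omega)^n\times L_2(\Omega)/\R\times L_2(\Omega)^{n^2}$. With viscosity $\nu$, the least squares functional measures
\[
\vec v\mapsto\int_\Omega\underline\theta:\nabla\vec v-p\divv\vec v+\nu^{-3/2}(\vec u\cdot\nabla)\vec u\cdot\vec v\,dx-\vec f(\vec v)
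\]
in wavelet coordinates of $H^1_0(\Omega)^n$, and $\divv\vec u-g$ and $\underline\theta-\nabla\vec u$ in $L_2$. As in \cite{RS}, we assume that the linearized Navier--Stokes operator at the solution is a homeomorphism with its range, so that (I)--(II) hold. We identify $L_2(\Omega)/\R$ with the mean-zero subspace.

For bases as in Sect.~\ref{Swav}, Theorem~\ref{pde} carries over. The convection term is a bounded quadratic map $H^1_0(\Omega)^n\to H^{-1}(\Omega)^n$, and its derivative is compact by the argument in part (i). All other blocks in $\bA$ are covered by Proposition~\ref{band}. In Condition~\ref{data}, $\vec f$ is approximated in $H^{-1}(\Omega)^n$ and $g$ in $L_2(\Omega)$. With $g_\eps$ in place of $g$, which changes $\phi$ by $\cO(\eps)$, the functionals in (s1) and (s2) are again piecewise polynomial. In part (iii), the benchmark becomes the best tree approximation of $(\vec u,p)$.

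So the \textbf{awgm} is instance optimal for every bulk parameter below one, with constants that depend on $\nu$ and on the linearized operator. The regularity assumptions made in \cite{RS} on the wavelets for $p$ and $\underline\theta$ are not needed.

\section{Adaptive finite element methods}\label{Safem}

The counting argument is not tied to wavelets. We adopt the setting of \cite[\S3.1]{DS}. Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz polytope, $f\in L_2(\Omega)$, and let $u\in H^1_0(\Omega)$ solve $-\Delta u=f$. Let $\mathbb T$ be the set of conforming newest vertex bisection refinements of a suitably initialized mesh $\tria_0$. For $\tria\in\mathbb T$, let $u_\tria$ be the Galerkin solution with Lagrange elements of degree $m$, and $\eta_\tria$ the standard residual estimator. With $\Pi_K$ the $L_2(K)$-projection onto the polynomials of degree $m-1$, the total error is given by
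\[
\err(\tria)^2:=\tfrac12\|\nabla(u-u_\tria)\|^2_{L_2(\Omega)}+\sum_{K\in\tria}|K|^{2/n}\|f-\Pi_Kf\|^2_{L_2(K)}.
\]
Given $\vartheta\in(0,1)$, the method marks a set $M_j\subset\tria_j$ with $\eta^2_{\tria_j}(M_j)\ge\vartheta\eta^2_{\tria_j}$ whose cardinality is minimal up to a fixed factor. Bisection of the marked simplices and completion give $\tria_{j+1}\in\mathbb T$. We use the following known facts.
\begin{enumerate}
\item[(f1)] $\err(\tria)\eqsim\eta_\tria$, $\err$ does not increase under refinement, and $\err(\tria_{j+l})\lesssim\alpha^l\err(\tria_j)$ for some $\alpha<1$ \cite{CKNS}, \cite[\S3.1]{DS}.
\item[(f2)] The smallest common refinement $\oplus$ of two meshes in $\mathbb T$ lies in $\mathbb T$, and $\#\tria_{i+1}-\#\tria_0\lesssim\sum_{j\le i}\#M_j$ \cite{BDD,Ste08,CKNS}.
\item[(f3)] $\|\nabla(u-u_\tria)\|_{L_2(\Omega)}^2\eqsim\sum_{K\in\tria}\min_{p}\|\nabla(u-p)\|_{L_2(K)}^2$, with $p$ running over the polynomials of degree $m$ \cite{Vee}.
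\item[(f4)] There is a $\tau=\tau(\vartheta)>0$ such that, if $\hat\tria\in\mathbb T$ refines $\tria_j$ and $\err(\hat\tria)\le\tau\err(\tria_j)$, then $\#M_j\lesssim\#\hat\tria-\#\tria_j$.
\end{enumerate}
For small $\vartheta$, (f4) is due to \cite{Ste07,CKNS}. For all $\vartheta<1$, it is the extended comparison lemma of Diening and Storn \cite[\S2.3 and \S3]{DS}, combined with (f1).

\begin{theorem}\label{afem}
For each $\vartheta\in(0,1)$ there are $c,C>0$, independent of $f$, such that for all $i$ with $\err(\tria_i)>0$ and all $\tria^*\in\mathbb T$,
\[
\err(\tria^*)\le c\err(\tria_i)\quad\Longrightarrow\quad\#\tria_{i+1}-\#\tria_0\le C(\#\tria^*-\#\tria_0).
\]
\end{theorem}

\begin{proof}
Let $I(\tria)$ be the set of simplices that have been bisected to create $\tria$ from $\tria_0$. Then $\#I(\tria)=\#\tria-\#\tria_0$ and $I(\tria\oplus\tria')=I(\tria)\cup I(\tria')$. For $\tria,\tria'\in\mathbb T$, define $\tria\wedge\tria'$ by $I(\tria\wedge\tria')=I(\tria)\cap I(\tria')$. Each of its simplices belongs to $\tria$ or to $\tria'$.

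This partition is conforming. Indeed, let $K,K'\in\tria\wedge\tria'$ intersect, with, say, $K\in\tria$. Since $K'$ is a union of simplices of $\tria$, the convex set $K\cap K'$ is a union of faces of $K$, and hence a face of $K$. By symmetry it is also a face of $K'$.

By (f3), $\err(\tria)^2$ is equivalent to a sum over $K\in\tria$ of nonnegative quantities that depend only on $K$. Therefore
\[
\err(\tria\wedge\tria')\lesssim\err(\tria)+\err(\tria'),
\]
which is a weak form of the lower diamond estimate of \cite{DKS}. For $j\le i$, put $\hat\tria_j:=\tria_j\oplus(\tria^*\wedge\tria_{j+L})$ if $j+L\le i$, and $\hat\tria_j:=\tria_j\oplus\tria^*$ otherwise. By (f1),
\[
\err(\hat\tria_j)\lesssim(c+\alpha^L)\err(\tria_j).
\]
So for small $c$ and large $L$, (f4) gives $\#M_j\lesssim\#(I(\hat\tria_j)\setminus I(\tria_j))$. These differences are subsets of $I(\tria^*)$. As in \eqref{count}, each element of $I(\tria^*)$ lies in at most $L$ of them. Now apply (f2).
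\end{proof}

\section{Conclusion}
Bulk chasing without coarsening is instance optimal. For general operators we determined the exact range of bulk parameters for which this holds. For the least squares problems of Rekatsinas and Stevenson, every bulk parameter below one can be used, and discontinuous wavelets are allowed for the flux. Two limitations of their theory remain. For nonlinear problems the initial approximation has to be close to the solution, and the bound on the work presupposes a routine that approximates the data.

\appendix
\section{Decay estimates}\label{Sdecay}

Let $\Phi=\{\varphi_\lambda\}$ be the basis of an $L_2$-space, or a partial derivative of the basis of an $H^1$-space. In both cases $\|\varphi_\lambda\|_{L_2(\Omega)}\lesssim1$, and $\int_\Omega\varphi_\lambda\,dx=0$ unless $S_\lambda$ meets $\partial\Omega$. For $\omega\in\cO_j$, a polynomial $p$, and $\ell\ge j$, we have
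\begin{equation}\label{loc}
\sum_{|\lambda|=\ell}\Big|\int_\omega p\varphi_\lambda\,dx\Big|^2\lesssim2^{j-\ell}\|p\|^2_{L_2(\omega)},
\end{equation}
cf.\ \cite[Prop.~A.4]{RS}. Indeed, by inverse inequalities, each of the $\cO(2^{(\ell-j)(n-1)})$ indices for which $S_\lambda$ meets $\partial\omega$ contributes $\lesssim2^{(j-\ell)n}\|p\|_{L_2(\omega)}^2$. Each of the $\cO(2^{(\ell-j)n})$ other indices with $S_\lambda\subset\omega$ contributes $\lesssim2^{(j-\ell)(n+2)}\|p\|_{L_2(\omega)}^2$, because $\varphi_\lambda$ has mean zero.

For the basis of an $H^1$-space, Sobolev's and H\"older's inequalities with $r=2n/(n+2)$, and then an inverse inequality, give
\begin{equation}\label{small}
\|\psi_\lambda\|_{L_2(\Omega)}\lesssim\|\psi_\lambda\|_{W^1_r(\Omega)}\lesssim2^{-|\lambda|},\qquad\|\psi_\lambda\|_{L_2(E)}\lesssim2^{-|\lambda|/2},
\end{equation}
for any union $E$ of facets of $\cO_{|\lambda|}$.

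\begin{proposition}\label{band}
Let $\Phi$ and $\Phi'$ be families as above, and let $d$ be a piecewise polynomial w.r.t.\ $\cO_0$. Then $\langle\Phi,d\,\Phi'\rangle_{L_2(\Omega)}$ and $\langle\Psi^{\VV_2},\Psi^\UU\rangle_{L_2(\Gamma_D)}$ are band-dominated.
\end{proposition}

\begin{proof}
It suffices to show that the block which couples the levels $\ell$ and $j$ has norm $\lesssim2^{-|\ell-j|/2}$. Dropping all blocks with $|\ell-j|>k$ then causes an error $\lesssim2^{-k/2}$, and by (w1) it leaves a band matrix.

For the first matrix, by symmetry let $\ell\ge j$. The function $d\sum_{|\nu|=j}v_\nu\varphi'_\nu$ is a piecewise polynomial w.r.t.\ $\cO_j$, with $L_2$-norm $\lesssim\|\bv\|$. Each $S_\lambda$ with $|\lambda|=\ell$ meets a bounded number of simplices of $\cO_j$. Now sum \eqref{loc} over $\cO_j$.

For the second matrix, let $w=\sum_{|\nu|=j}v_\nu\psi^\UU_\nu$. By \eqref{small} and an inverse inequality, $\|w\|_{L_2(\Gamma_D)}\lesssim2^{-j/2}\|\bv\|$ and $|w|_{H^1(\Gamma_D)}\lesssim2^{j/2}\|\bv\|$. By (w3) and (g1), $\sum_{|\lambda|=\ell}|\int_{\Gamma_D}\psi_\lambda^{\VV_2}w\,ds|^2$ is $\lesssim2^\ell\|w\|^2_{L_2(\Gamma_D)}$, and for $\ell>0$ it is also $\lesssim2^{-\ell}|w|^2_{H^1(\Gamma_D)}$. Use the first bound for $\ell\le j$, and the second for $\ell>j$.
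\end{proof}

The next result extends \cite[Props.~A.1, A.3--A.6]{RS} to functionals with jump terms on interior facets. Such terms are handled for multilevel frames in \cite{BEEV}.

\begin{proposition}\label{tail}
Let $X$ be an $L_2$-space, an $H^1$-space or $\VV_2$, and let $\phi\in X'$ be piecewise polynomial w.r.t.\ a tiling $\tria$. Then, uniformly in $\tria$, $k$ and $\phi$,
\[
\big\|\phi(\Psi^X)|_{\vee_X\setminus\Lambda^X(\tria,k)}\big\|\lesssim2^{-k/2}\|\phi\|_{X'}.
\]
\end{proposition}

\begin{proof}
If $X$ is a mean-zero subspace, we subtract a multiple of $v\mapsto\int_\Omega v\,dx$ from $\phi$, so that it annihilates constants. This does not change $\phi$ on $X$, and its norm on the full space is then $\lesssim\|\phi\|_{X'}$. So we may use test functions with nonzero mean.

For $\lambda\notin\Lambda^X(\tria,k)$, all tiles that meet $S_\lambda$ have level less than $|\lambda|-k$. In particular, their number is bounded. For an $L_2$-space, the claim thus follows by summing \eqref{loc} over $\omega\in\tria$ and $\ell>|\omega|+k$.

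Let $X=\VV_2$, and let $E$ run over the facets in $\Gamma_D$ of the tiles, with $|E|$ the level of the tile. By (w3), the square of the left-hand side is $\lesssim2^{-k}\sum_E2^{-|E|}|p_2|^2_{H^1(E)}$. Let $w\in H^1(\Omega)$ be any extension of $p_2$, and $\omega$ the tile of $E$. Inverse, trace and Poincar\'e inequalities give
\[
2^{-|E|}|p_2|^2_{H^1(E)}\lesssim2^{|E|}\min_{t\in\R}\|p_2-t\|_{L_2(E)}^2\lesssim|w|^2_{H^1(\omega)}.
\]
Sum over $E$, and minimize over $w$.

Finally, let $X$ be an $H^1$-space. Let $\cE$ consist of the facets of tiles that either lie in $\partial\Omega$ but not in $\Gamma$, or are interior and such that the adjacent simplex of the same level is contained in a tile. Up to null sets, these facets partition the skeleton of $\tria$ outside $\Gamma$. For $E\in\cE$, let $|E|$ be that level, and $\omega_E$ the union of the one or two simplices of level $|E|$ that contain $E$. Integration by parts gives
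\[
\phi(v)=\sum_{\omega\in\tria}\int_\omega R_\omega v\,dx+\sum_{E\in\cE}\int_EJ_Ev\,ds
\]
with polynomials $R_\omega$ and $J_E$. Put
\[
\eta_1^2:=\sum_{\omega\in\tria}4^{-|\omega|}\|R_\omega\|^2_{L_2(\omega)},\qquad\eta_2^2:=\sum_{E\in\cE}2^{-|E|}\|J_E\|^2_{L_2(E)}.
\]
By \eqref{small}, for $\lambda\notin\Lambda^X(\tria,k)$ we have
\[
|\phi(\psi_\lambda)|^2\lesssim4^{-|\lambda|}\sum_\omega\|R_\omega\|^2_{L_2(\omega\cap S_\lambda)}+2^{-|\lambda|}\sum_E\|J_E\|^2_{L_2(E\cap S_\lambda)}.
\]
By (g1), the sum over these $\lambda$ is $\lesssim4^{-k}\eta_1^2+2^{-k}\eta_2^2$. It remains to show that $\eta_1+\eta_2\lesssim\|\phi\|_{X'}$.

The usual bubble functions \cite{Ver} provide $v_\omega\in H^1_0(\omega)$, and $v_E\in H^1(\Omega)$ supported in $\omega_E$ and vanishing on all facets of its simplices other than $E$, such that
\begin{gather*}
\int_\omega R_\omega v_\omega\,dx\gtrsim4^{-|\omega|}\|R_\omega\|_{L_2(\omega)}^2\gtrsim\|v_\omega\|^2_{H^1(\Omega)},\\
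\int_EJ_Ev_E\,ds\gtrsim2^{-|E|}\|J_E\|_{L_2(E)}^2\gtrsim\|v_E\|^2_{H^1(\Omega)}+4^{|E|}\|v_E\|^2_{L_2(\Omega)}.
\end{gather*}
Testing $\phi$ with $\sum_\omega v_\omega$ gives $\eta_1\lesssim\|\phi\|_{X'}$.

Although $\tria$ need not be graded, the $\omega_E$ have bounded overlap. To see this, fix a tile $\omega$ and one of its $n+1$ facets. The $E\in\cE$ contained in this facet have disjoint relative interiors. So the simplices $\omega_E\cap\omega$ are not nested, and hence they have disjoint interiors. Moreover, $|E|\ge|\omega|$ for these $E$. Testing $\phi$ with $v=\sum_Ev_E$ therefore gives
\[
\eta_2^2\lesssim\phi(v)-\sum_{\omega}\int_\omega R_\omega v\,dx\lesssim(\|\phi\|_{X'}+\eta_1)\,\eta_2 ,
\]
which completes the proof.
\end{proof}

\end{document}
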